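\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\ok}{\overline{k}}
\newcommand{\oK}{\overline{K}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\Rp}{\mathrm{R}p_*}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\begin{document}

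\title[Rationality of intersections of two quadrics]{Stokes decompositions and rationality\\ of singular intersections of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which complete intersections of two quadrics in $\bP^5$, with arbitrary singularities, are rational over a field of characteristic $0$. More generally, we solve the rationality problem for all fibrations in quadric surfaces over the projective line. The obstruction comes from the Stokes structure of quantum cohomology, and can be non-trivial when those given by the intermediate Jacobian vanish. In particular, none of the real threefolds $x^2+y^2+z^2=u\,p(u)$ of Colliot-Th\'el\`ene and Pirutka is rational.
\end{abstract}

\maketitle

\section*{Introduction}

A variety over a field $k$ is \emph{$k$-rational} if its function field is purely transcendental over $k$. Benoist and Wittenberg \cite[Theorem A]{BW} proved that a smooth complete intersection of two quadrics in $\bP^5_k$ is $k$-rational exactly when it contains a $k$-line. Over $\R$, and then over subfields of $\C$, this was obtained by Hassett and Tschinkel \cite{HT1,HT2}.

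Our main result removes the smoothness hypothesis in characteristic $0$. Call an intersection of two quadrics in $\bP^5_k$ \emph{toric} if it has equations $x_0x_1=x_2x_3=x_4x_5$ in suitable coordinates over $\ok$. Its \emph{torus} is the identity component of its group of linear automorphisms.

\begin{ithm}[\S\ref{parA}]
\label{A}
Let $k$ be a field of characteristic $0$. Let $X\subset\bP^5_k$ be a geometrically integral complete intersection of two quadrics which is not a cone. Then $X$ is $k$-rational if and only if it has a smooth $k$-point and at least one of the following holds:
\begin{enumerate}[(i)]
\item $X$ contains a $k$-line;
\item $X$ has a singular $k$-point;
\item $X$ contains a quadric surface $\Sigma$ over $k$, and the generic member of the pencil of quadric surfaces residual to $\Sigma$ in hyperplane sections has a rational point;
\item $X$ is toric and its torus is $k$-rational.
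\end{enumerate}
\end{ithm}

That these conditions suffice is classical (see \cite{CTSSD}); the point is that there is no other way for $X$ to be rational. If $X$ is smooth, only (i) can occur. Condition (iv) is read off from the Galois action on the six nodes of $X$, by Kunyavski\u{\i}'s classification of three-dimensional tori \cite{Kun}. A cone is rational if and only if its base is (Remark~\ref{cones}).

We deduce Theorem \ref{A} from a three-dimensional counterpart of Iskovskikh's criterion for conic bundle surfaces \cite{Isk}. Let $\varphi$ be a non-degenerate quadratic form of rank $4$ over $k(t)$. Let $n$ be the number of geometric points of $\bP^1_k$ at which its discriminant has odd valuation. Let $m$ be the number of geometric points lying over closed points at which both residue forms of $\varphi$ are anisotropic of rank $2$. The function field of $\varphi$ is $k$-rational when $\varphi$ is isotropic, so only the anisotropic case is at issue.

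\begin{ithm}[\S\ref{parB}]
\label{B}
Let $k$ be a field of characteristic $0$, let $\varphi$ be an anisotropic form of rank $4$ over $k(t)$, and let $Y$ be a smooth projective model over $k$ of the quadric $\{\varphi=0\}$.
\begin{enumerate}[(i)]
\item If $n+m\geq5$, then $Y$ is not $k$-rational.
\item If $n+m=4$, then $Y$ is $k$-rational if and only if $\varphi$ is similar to $\varphi_0+t\varphi_1$ for some quadratic forms $\varphi_0,\varphi_1$ over $k$.
\item If $n+m\leq3$ and $Y(k)\neq\varnothing$, then $Y$ is $k$-rational, or else $n=0$ and $Y$ is birational to a toric intersection of two quadrics.
\end{enumerate}
\end{ithm}

\begin{icor}[\S\ref{parC}]
\label{Cor}
Let $R$ be a real closed field and let $g\in R[t]$ be separable of degree $\geq3$. The threefold $x^2+y^2+z^2=g(t)$ is $R$-rational if and only if $g\geq0$ on $R$.
\end{icor}

This covers the threefolds $x^2+y^2+z^2=u\,p(u)$, with $p$ positive, of Colliot-Th\'el\`ene and Pirutka \cite{CTP}. Their real locus is connected, the known obstructions from their intermediate Jacobian vanish, and many of them are universally $\mathrm{CH}_0$-trivial. Benoist and Pirutka \cite{BP} showed that some are irrational over the field of real Puiseux series, and left every case over $\R$ open. When $\deg p=2$ they are birational to singular intersections of two quadrics, so Theorem \ref{A} is beyond the reach of the obstructions of \cite{BW}.

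\medskip

The substitute we use is suggested by the expectation that the derived category of a rational threefold is built from those of points and curves (see \cite{ABB} for quadric fibrations). The difficulty is that semiorthogonal decompositions are not unique. Quantum cohomology should single out a canonical one, up to mutation. This picture is due to Dubrovin \cite{Dub}, Galkin, Golyshev and Iritani \cite{GGI}, and Sanda and Shamoto \cite{SS}. Its application to rationality is the idea behind the atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which rest on Iritani's formal blow-up formula \cite{Ir23}. See \cite{Gue} for a refinement involving integral Hodge structures, and \cite{CKPZ} for applications to conic bundles.

Formal decompositions do not record which classes are defined over $k$. For that, we need Iritani's decomposition to be compatible with Orlov's. This was conjectured by Iritani and proved by him for certain toric blow-ups \cite{Ir20}. Results in this direction were obtained by Milanov and Xia \cite{MX} for blow-ups of points, and by Shen and Shoemaker \cite{ShSh} along the extremal ray. We give a proof of the case we need, that of a curve in a threefold, and deduce the following obstruction.

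\begin{ithm}[Theorem \ref{thstandard}]
\label{D}
Let $Y$ be a smooth projective $k$-rational threefold, with $k\subseteq\C$. Then the quantum cohomology of $Y$ converges. At a general Galois-invariant parameter, its Stokes decomposition is cut out by correspondences defined over $k$. Each piece either contains a class $v$ defined over $k$ with $\chi(v,v)>0$, or is isometric, together with its lattices of classes over $k$ and over $\ok$, to the even cohomology of a curve over $k$.
\end{ithm}

The proof uses weak factorization and complex analysis. Unlike \cite{BW}, it gives nothing in positive characteristic.

Sections \ref{sec1} and \ref{sec2} contain preliminaries on differential equations and on quantum cohomology. Theorem \ref{D} is proved in Section \ref{sec3} and applied to quadric surface bundles in Section \ref{sec4}. Theorems \ref{A} and \ref{B} follow in Section \ref{sec5}.

\subsection*{Notation and conventions}
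The field $k$ has characteristic $0$, and $\Gamma_k=\mathrm{Gal}(\ok/k)$. In Sections \ref{sec2} and \ref{sec3} it is a subfield of $\C$. Three facts on quadratic forms are used freely. Witt indices do not change under extensions of odd degree (Springer). The degree map is injective on $\mathrm{CH}_0$ of a smooth quadric surface (Swan, Karpenko); see \cite{EKM} for both. Finally, $\psi_0+t\psi_1$ has a totally isotropic subspace of dimension $d$ over $k(t)$ if and only if $\psi_0$ and $\psi_1$ have a common one over $k$ (Amer \cite{Amer}).

\section{Differential equations}
\label{sec1}

\subsection{Stokes decompositions}
\label{parStokes}
Let $U$ and $\mu$ be endomorphisms of a finite-dimensional complex vector space $H$. We consider the solutions, on the universal cover of $\C^*$, of
\begin{equation}
\label{ode}
z\partial_zs=(z^{-1}U-\mu)s.
\end{equation}
Set $\rho_\theta(s)=-\limsup_{r\to0}r\log\|s(re^{i\theta})\|$. We call $\theta\in\R$ \emph{admissible} if $u\mapsto\re(ue^{-i\theta})$ is injective on the set of eigenvalues of $U$.

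Let $\theta$ be admissible. By the splitting lemma \cite[\S\S3.2 and 7.2]{Bal}, some gauge transformation on the sector $\theta\leq\arg z\leq\theta+\pi$, with asymptotic expansion $1+O(z)$, makes \eqref{ode} block diagonal with respect to the generalized eigenspaces of $U$. Hence the space of solutions is a direct sum $\bigoplus_uA_u$, where $\dim A_u$ is the multiplicity of the eigenvalue $u$, and
\begin{equation}
\label{rates}
\rho_{\theta'}\Big(\sum s_u\Big)=\min\{\re(ue^{-i\theta'}):s_u\neq0\}\qquad(s_u\in A_u,\ \theta\leq\theta'\leq\theta+\pi).
\end{equation}
This is the \emph{Stokes decomposition} in the direction $\theta$. It is characterized by \eqref{rates}, hence functorial. The subspaces $\{\rho_\theta\geq c\}$ form the \emph{Stokes flag}.

\subsection{Families}
\label{parfam}
A \emph{family} with parameters $x=(T,t_1,\dots,t_N)$ is a collection of commuting operators
$$T\partial_T+z^{-1}B_0(x),\qquad\partial_{t_a}+z^{-1}B_a(x),\qquad z\partial_z-z^{-1}U(x)+\mu,$$
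where $B_a,U\in\End(H)[[x]]$ and $B_0(0)$ is nilpotent. Its \emph{central system} is \eqref{ode} with $U=U(0)$. There is a unique $M\in\End(H)[z^{-1}][[x]]$ with $M(0)=1$ such that conjugation by $M$ turns the constant family
$$T\partial_T+z^{-1}B_0(0),\qquad\partial_{t_a},\qquad z\partial_z-z^{-1}U(0)+\mu$$
into the given one. If $B^{(j)}$ is the part of degree $j$ in $x$ of $B_0+\sum t_aB_a$, the homogeneous parts of $M$ are given by
\begin{equation}
\label{rec}
(d+z^{-1}\mathrm{ad}\,B_0(0))M_d=-z^{-1}\sum_{j\geq1}B^{(j)}M_{d-j}.
\end{equation}
In particular $M=1$ at $z=\infty$.

\begin{lem}
\label{estimate}
If the family converges, then for every $\delta>0$ there is a neighbourhood of $x=0$ on which $M^{\pm1}$ converge for all $z\neq0$ and are uniformly $O(e^{\delta/|z|})$.
\end{lem}

\begin{proof}
Suppose that $(\mathrm{ad}\,B_0(0))^K=0$. For large $C$, one has $\|B^{(j)}\|\leq(C|x|)^j$, and the norm of $z^{-1}(d+z^{-1}\mathrm{ad}\,B_0(0))^{-1}$ is at most $(1+C/(d|z|))^K-1$. By \eqref{rec}, for $0<\eta<1$,
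$$\|M_d\|\leq(C|x|)^d\prod_{j=1}^d\Big(1+\frac{C}{j|z|}\Big)^K\leq(C\eta^{-K}|x|)^d(1-\eta)^{-K(1+C/|z|)},$$
since $\prod_{j\leq d}(1+w/j)$ is the coefficient of $\eta^d$ in $(1-\eta)^{-1-w}$. Take $\eta$ small, then $x$ small. For $M^{-1}$, use the dual family.
\end{proof}

Let $\Psi$ be an isomorphism, with coefficients in $\C[[z]][[x]]$, between two families with matrices $M$ and $M'$. Put $\Psi_0=\Psi|_{x=0}$. A morphism between constant families does not depend on $x$, so
\begin{equation}
\label{birk}
\Psi=M'\Psi_0M^{-1}.
\end{equation}
By uniqueness of Birkhoff factorizations, $M'$ is the only element of $1+z^{-1}\End(H)[z^{-1}][[x]]$ for which $M'\Psi_0M^{-1}$ has no negative powers of $z$ (compare \cite{HYZZ}).

\begin{lem}
\label{transport}
Assume that $\Psi_0$ is $1$-summable in all non-real directions. Let $G_+$ and $G_-$ be its sums in the directions $\pi/2$ and $3\pi/2$. If one of the two families converges, so does the other. In that case, for small $x$, the matrix $M'G_+M^{-1}$ and its inverse are $O(|z|^{-1/2})$ as $z\to0$ along any ray in the open upper half-plane.
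\end{lem}

\begin{proof}
By symmetry, assume that the first family converges. On the closed upper (resp.\ lower) half of a small disc, $G_+$ (resp.\ $G_-$) is bounded with bounded inverse. On the real diameter, $G_-^{-1}G_+-1=O(e^{-c/|z|})$ for some $c>0$. We look for matrices $R_\pm$ holomorphic in the two half-discs and $R_\infty$ holomorphic outside the disc, with $R_\infty(\infty)=1$ and
\begin{align*}
R_\pm&=R_\infty\,G_\pm M^{-1}G_\pm^{-1}&&\text{on the circle,}\\
R_+&=R_-\,G_-M(G_-^{-1}G_+)M^{-1}G_+^{-1}&&\text{on the diameter.}
\end{align*}
By Lemma \ref{estimate} with $2\delta<c$, the jump matrices are holomorphic functions of $x$ with values in $L^\infty$. They equal $1$ at $x=0$. For small $x$, this Riemann--Hilbert problem is therefore solved by a Neumann series \cite[\S7.5]{Dei}, and $R-1$ is the Cauchy transform of an $L^2$ density depending holomorphically on $x$. In particular $R_\pm=O(|\mathrm{Im}\,z|^{-1/2})$ near $0$.

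The matrices $R_\infty$ and $R_\pm G_\pm MG_\pm^{-1}$ have matching boundary values. They glue to a matrix $M''$ which is holomorphic on $\bP^1\setminus\{0\}$. Each Taylor coefficient of $M''$ in $x$ is $O(|z|^{-N}|\mathrm{Im}\,z|^{-1/2})$ for some $N$, hence is a polynomial in $z^{-1}$. Expanding the identity $M''G_+M^{-1}=R_+G_+$ along the imaginary axis shows that $M''\Psi_0M^{-1}$ has no negative powers of $z$. Thus $M''=M'$. This proves the convergence and the first bound. The dual families give the second.
\end{proof}

\section{Quantum cohomology}
\label{sec2}

In this section $Y$ is smooth and projective over $k\subseteq\C$. It is a curve, or is $\ok$-rational of dimension $\leq3$. Thus $H(Y):=H^{\mathrm{even}}(Y(\C),\C)$ is spanned by algebraic classes, and $\Gamma_k$ acts on it through a finite quotient, preserving Gromov--Witten invariants. We grade $H(Y)$ by codimension.

\subsection{Lattices}
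Let $K(Y)\subseteq\oK(Y)\subset H(Y)$ be the images of $K_0(Y)$ and $K_0(Y_{\ok})$ by the Chern character. The Euler form $\chi$ extends to a non-degenerate bilinear form on $H(Y)$. We write $W^\perp=\{w:\chi(W,w)=0\}$.

A linear map $H(Y)\to H(Y')$ is \emph{$k$-algebraic} if it is induced by a kernel in $K_0(Y\times_kY')$. Such maps respect $K$ and $\oK$. They are stable under composition and, by duality, under the adjunction $e\mapsto e^*$ defined by $\chi(ev,w)=\chi(v,e^*w)$.

\subsection{The quantum connection}
Write $\tau=\tau_0+\tau_1+\tau'\in H(Y)$, with components of degrees $0$, $1$ and $\geq2$. Let $\omega$ be an ample class defined over $k$. Up to its classical part, the genus $0$ potential is $\sum_{\beta\neq0}e^{\tau_1\cdot\beta}P_\beta(\tau')$, where $P_\beta$ is a polynomial of degree $O(\omega\cdot\beta)$. We call $Y$ \emph{convergent} if the coefficients of $P_\beta$ are bounded by $C^{\omega\cdot\beta}$ for some $C$. Curves and $\bP^3$ are convergent (see \cite{Ir07}).

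If $Y$ is convergent, let $\sU(Y)$ be the set of $\tau\in H(Y)^{\Gamma_k}$ near which the potential converges normally. It is stable under subtracting positive multiples of $\omega$, and such a translation moves any given compact subset of $H(Y)^{\Gamma_k}$ into it. So $\sU(Y)$ is connected.

The quantum connection consists of the operators $\partial_\alpha+z^{-1}\alpha\star_\tau$, for $\alpha\in H(Y)$, and $z\partial_z-z^{-1}U+\mu$. Here $\mu=\deg-\frac12\dim Y$ and $U$ is quantum multiplication by $c_1(Y)+(1-\deg)\tau$. For the Poincar\'e pairing $(\cdot,\cdot)$, the operator $U$ is symmetric and $\mu$ is skew. Let $L(\tau,z)$ be the usual fundamental solution, whose term with $\beta=0$ is $e^{-\tau/z}$. Let $\hG_Y$ be the Gamma class and put $\Ch(v)=(2\pi i)^{\deg}v$. By \cite{Ir09,GGI}, the flat sections are the
$$s_v(\tau,z)=L(\tau,z)z^{-\mu}z^{c_1(Y)}\hG_Y\Ch(v),\qquad v\in H(Y),$$
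and they satisfy
\begin{equation}
\label{pairing}
(s_v(e^{-\pi i}z),s_w(z))=(2\pi)^{\dim Y}\chi(v,w),\qquad s_v(e^{2\pi i}z)=\pm s_{v\otimes\omega_Y^{-1}}(z).
\end{equation}
We use $v\mapsto s_v$ to view Stokes decompositions as decompositions of $H(Y)$. Number the pieces $A_1,A_2,\dots$ by decreasing $\re(ue^{-i\theta})$. Letting $z\to0$ with $\arg z=\theta+\pi$ in \eqref{pairing} gives
\begin{equation}
\label{semi}
\chi(A_a,A_b)=0\qquad\text{for }a<b.
\end{equation}
Consequently the Stokes flag $(W_a)$ determines the decomposition: $A_a=W_a\cap W_{a-1}^\perp$.

\subsection{Standard varieties}

\begin{Def}
A decomposition of $H(Y)$ is \emph{standard} if its projectors are $k$-algebraic and each piece $A$ satisfies one of the following conditions:
\begin{enumerate}[(a)]
\item there is $v\in A\cap K(Y)$ with $\chi(v,v)>0$;
\item for some smooth projective connected curve $B$ over $k$, there is a $\chi$-isometry $A\simeq H(B)$ identifying $A\cap K(Y)$ with $K(B)$ and $A\cap\oK(Y)$ with $\oK(B)$.
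\end{enumerate}
\end{Def}

Call $\tau\in\sU(Y)$ \emph{general} if $U$ has the largest possible number of distinct eigenvalues at $\tau$.

\begin{prop}
\label{indep}
If the Stokes decomposition is standard for one general $\tau$ and one admissible $\theta$, it is so for all of them.
\end{prop}

When this holds, we say that the convergent variety $Y$ is \emph{standard}.

\begin{proof}
Let $(A_a)$ be standard at $(\tau,\theta)$, with projectors $e_a$. By \eqref{semi}, the identity map $\bigoplus\mathrm{Im}(e_b)\to\bigoplus\mathrm{Im}(e_a^*)$ is block triangular. Hence $e_a^*:A_a\to\mathrm{Im}(e_a^*)$ is invertible, with inverse $e_a$. Let $W$ be a sum of some of the $A_a$, with projector $e$. The map $e^*:W\to\mathrm{Im}(e^*)$ is triangular with these diagonal blocks, so it has a $k$-algebraic inverse. As $\mathrm{Ker}(e^*)=W^\perp$, the projector $P_W$ onto $W$ along $W^\perp$ is $k$-algebraic.

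Let $\theta'\in(\theta,\theta+\pi)$ be admissible. By \eqref{rates}, consecutive steps of the flag at $\theta'$ have the form $W\subset W\oplus A_a$. The corresponding piece is $(1-P_W)A_a$, with projector $P_{W\oplus A_a}-P_W$. The map $1-P_W$ from $A_a$ to this piece has inverse $e_a$, so it respects the lattices. It is an isometry, because \eqref{semi} forces $P_WA_a\subseteq\bigoplus_{b>a}A_b$. So the decomposition at $\theta'$ is standard. Iterating and using the second formula of \eqref{pairing}, we reach all admissible directions.

By Gr\"onwall's inequality, $\rho_\theta(s_v)$ is a locally Lipschitz function of $\tau$, uniformly in $v\neq0$. It takes its values among the $\re(ue^{-i\theta})$. The Stokes flag is therefore locally constant near a general $\tau$. The general points form the complement of a proper analytic subset of $\sU(Y)$, which is connected.
\end{proof}

By \cite[Theorem 5.0.1]{GGI}, the Stokes pieces of a projective space are spanned by the classes of a full exceptional collection. Every endomorphism of $K_0(\bP^3_k)$ is $k$-algebraic, so $\bP^3_k$ is standard. For $\bP^1$, with $\tau=\pt\cdot\log q$, $q>0$ and $\theta=0$, one has
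\begin{equation}
\label{P1}
A_{2\sqrt q}=\C[\sO],\qquad A_{-2\sqrt q}=\C[\sO(-1)].
\end{equation}
Every connected curve $B$ over $k$ is standard. If its geometric components have genus $\geq1$, there is a single piece. Otherwise there are two, given by \eqref{P1} on each component. The first projector is push-forward followed by pull-back along $B\to\mathrm{Spec}\,H^0(B,\sO_B)$, and the classes $[\sO_B]$ and $[\sO_B]+[\omega_B]$ verify (a).

\subsection{Boundary points}
\label{parbd}
Let $\tau^\circ\in H(Y)^{\Gamma_k}$ and let $D$ be a divisor class over $k$. We consider three situations:
\begin{enumerate}[(1)]
\item $D$ is ample;
\item $Y$ is the blow-up of a threefold along a smooth curve, $D$ is the pull-back of an ample class, and $\tau^\circ=0$;
\item $Y$ is convergent, $D$ is nef, and $\tau^\circ\in\sU(Y)$.
\end{enumerate}
In each, substituting $\tau=\tau^\circ+t+D\log T$ in the quantum connection gives a family in the sense of \S\ref{parfam}, with $x=(T,t)$ and $t\in H(Y)$. By \eqref{rec},
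\begin{equation}
\label{unit}
M\cdot1=1-t/z+O(z^{-2}).
\end{equation}
The central system involves only the classes $\beta$ with $D\cdot\beta=0$. Keeping only these classes in $L$ defines its solutions $s_v^0$, and $s_v=MT^{-D/z}s_v^0$.

\begin{lem}
\label{germ}
In cases (1) and (2), the family converges if and only if $Y$ is convergent. Then $\tau\in\sU(Y)$ for small invariant $x$ with $T\neq0$.
\end{lem}

\begin{proof}
Fix a polydisc. For polynomials of degree $N$, the largest coefficient and the supremum on this polydisc are comparable up to a factor $C^N$. In case (1), the coefficient of $T^d$ in the potential is a polynomial of degree $O(d)$ in $t'$ and in exponentials of coordinates of $t_1$. In case (2), the dimension axiom shows that the classes $\beta$ occurring in the coefficient of $T^dt'^a$ have norm $O(d+|a|)$, while $d+|a|=O(\|\beta\|)$. In both cases, convergence near $x=0$ thus amounts to the exponential bound on the $P_\beta$, which gives normal convergence there.
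\end{proof}

\begin{lem}
\label{degen}
In case (3), if $Y$ is standard, the Stokes decomposition of the central system is obtained by grouping the pieces of a standard decomposition.
\end{lem}

\begin{proof}
By Lemma \ref{estimate}, $\rho_\theta(s_v)$ tends to $\rho_\theta(s^0_v)$ as $x\to0$, uniformly in $v\neq0$ and $\theta$. Take $x$ small with $\tau$ general, and increase $\theta$ slightly to make it admissible at $\tau$. The flag at $\tau$ then refines the central flag, and \eqref{semi} concludes.
\end{proof}

\section{Rational threefolds}
\label{sec3}

\subsection{Main statement}

\begin{thm}
\label{thstandard}
Smooth projective $k$-rational threefolds are standard.
\end{thm}

\begin{prop}
\label{blowup}
Let $X$ be a smooth projective $\ok$-rational threefold and let $p:Y\to X$ be the blow-up of a smooth connected curve $Z$ over $k$. Then $Y$ is standard if and only if $X$ is.
\end{prop}

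\begin{proof}[Proof of Theorem \ref{thstandard}, assuming Proposition \ref{blowup}]
By \cite[Theorem 0.3.1]{AKMW}, a $k$-rational threefold is linked to $\bP^3_k$ by blow-ups and blow-downs of smooth projective threefolds along smooth centres defined over $k$. Closed points can be avoided as centres. Indeed, a closed point $P$ lies on a smooth curve $Z$. Blowing up $P$ and then the strict transform of $Z$ has the same effect as blowing up $Z$ and then the fibre over $P$: both give the blow-up of the product of the two ideals.
\end{proof}

The rest of this section proves Proposition \ref{blowup}. Let $i:Z\to X$ and $j:E\to Y$ be the inclusions of the centre and of the exceptional divisor, and let $\varpi:E\to Z$ be the projection. Put $\nu=c_1(N_{Z/X})$ and $\epsilon=E|_E$. Classes on $Y$ are written uniquely as $p^*a+j_*\varpi^*b$. Let $\iota:H(Z)\to H(Y)$ be induced by the functor
$$\mathcal F\mapsto j_*\big(\varpi^*(\mathcal F\otimes\det N_{Z/X}^{-1})\otimes\sO_E(E)\big),$$
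let $\Rp$ be the $K$-theoretic push-forward, and let $p^!$ be its adjoint. By Orlov's blow-up formula, $\iota$ and $p^!$ are $k$-algebraic isometric embeddings, and
\begin{equation}
\label{orlov}
\mathrm{Ker}(\Rp)=\mathrm{Im}(\iota),\qquad\mathrm{Im}(\iota)^\perp=\mathrm{Im}(p^!),\qquad1=\iota\iota^*+p^!\Rp.
\end{equation}

\subsection{The formal decomposition}
Fix an ample class $\omega$ on $X$. We use the families of \S\ref{parbd} for $Y$, $X$ and $Z$, with $D=p^*\omega$, $\omega$ and $i^*\omega$.

\begin{thm}[Iritani]
\label{iritani}
There is a class $\tau^\circ_X\in[Z]+\C\,\pt$ with the following property. Put $\tau^\circ_Y=0$ and $\tau_Z^\circ=-1+\pi i\nu$. After an invertible formal change of variables $(T,t_Y)\mapsto(T,t_X,t_Z)$, there is an isomorphism $\Psi$, over $\C[[z]][[x]]$, from the family of $Y$ to the sum of those of $X$ and $Z$. It satisfies
\begin{equation}
\label{lead}
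z^\mu\Psi_0z^{-\mu}(p^*a+j_*\varpi^*b)=(a,\sqrt{-1}\,b)+O(z).
\end{equation}
\end{thm}

This is the even part of \cite[Theorem 5.18]{Ir23} in codimension $2$; see \cite[\S2, (a)--(e)]{Ir26} for the properties used. We have put $Q^d=T^{\omega\cdot d}$ and $\mathfrak q=1$. The latter substitution is legitimate by homogeneity, which also turns the error terms $O(\mathfrak q^{-1})$ into the $O(z)$ of \eqref{lead}.

If $Z_\C$ is disconnected, one may apply that theorem to one component at a time. The initial values of $\Psi$ and of the change of variables for a component \cite[proof of Lemma 10]{Ir26} differ from the classical ones only by terms local to that component. By Birkhoff factorization, $\Psi_0$ is then independent of the variables $\mathfrak q$ of the other components. By \eqref{birk}, each coefficient of $\Psi$ and of the change of variables is a Laurent polynomial in these variables, so they too can be set equal to $1$.

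In the gauge $z^\mu s$, the central systems of $X$ and $Z$ have matrices $c_1(X)+O(z)$ and $c_1(Z)-1/z$. This has two consequences. First, $\Psi_0$ solves a linear equation whose exponential factors are $1$ and $e^{\pm1/z}$, so it is $1$-summable in non-real directions. Second, a formal automorphism of the sum of these systems which is $1+O(z)$ in this gauge is the identity. So \eqref{lead} characterizes $\Psi_0$, which is therefore $\Gamma_k$-equivariant. By \eqref{birk} and \eqref{unit}, so is the change of variables.

\subsection{The central system}
The next computation is of the kind carried out in \cite{ShSh}.

\begin{lem}
\label{central}
Put $z=e^{\pi i}/w$ and let $w\to+\infty$. For $v\in H(Y)$ and $u\in H(Z)$,
\begin{align*}
z^\mu s_v^0&=p^*\big(z^{c_1(X)}\hG_X\Ch(\Rp v)\big)+O(w^{-1/3}),\\
z^\mu s^0_{\iota u}&=2\pi i\,j_*\varpi^*(z^\mu s_u^0)+O(w^{-1/3}e^{-w}).
\end{align*}
\end{lem}

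\begin{proof}
One has $\epsilon^2=\nu\epsilon$ and $p^*i_*b=j_*((\nu-\epsilon)\varpi^*b)$. Hence, for $\phi\in\C[[\nu]][[s]]$,
\begin{equation}
\label{key}
j_*(\phi(\epsilon)\varpi^*b)=j_*\varpi^*(\phi(\nu)b)-p^*i_*\Big(\frac{\phi(\nu)-\phi(0)}{\nu}\,b\Big),
\end{equation}
the division being performed in $\C[[\nu]]$. For dimension reasons, the only curves contributing to $U(0)$ are the fibres of $\varpi$. They contribute $j_*\varpi^*\varpi_*j^*$, which sends $p^*a+j_*\varpi^*b$ to $-j_*\varpi^*b$. Write $z^\mu s_v^0=z^{p^*c_1(X)}\eta$ and $\eta=p^*a+j_*\varpi^*b$. The central system becomes
\begin{equation}
\label{ab}
w\partial_wa=-i_*b,\qquad w\partial_wb=i^*a+(\nu-w)b,
\end{equation}
and $\eta$ is its only solution such that
\begin{equation}
\label{init}
\eta=w^Ee^{-\pi iE}\hG_Y\Ch(v)+o(1)\qquad(w\to0).
\end{equation}

Suppose that $v=\iota u$, and put $b_0=2\pi i\,e^{-2\pi i\nu}\hG_Z\Ch(u)$. One has $\hG_Y|_E=\hG_Z\Gamma(1+\epsilon)\Gamma(1-\epsilon)\Gamma(1+\nu-\epsilon)$. By Riemann--Roch and the reflection formula, the main term of \eqref{init} is $j_*(w^\epsilon\Gamma(1+\nu-\epsilon)\varpi^*b_0)$. Set
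$$b=w^\nu e^{-w}b_0,\qquad a=i_*\Big(b_0\int_w^\infty r^{\nu-1}e^{-r}dr\Big).$$
This solves \eqref{ab}, as $i^*i_*=0$. The integral is $(\Gamma(1+\nu)-w^\nu)/\nu+o(1)$ as $w\to0$, so \eqref{init} holds by \eqref{key}. Since $z^\mu s_u^0=e^{-w}e^{-\pi i\nu}z^{c_1(Z)}\hG_Z\Ch(u)$, we obtain the second formula, and the first for $v=\iota u$.

By $H(X)$-linearity, it remains to treat $v=[\sO_Y]$. Put
$$g(s)=e^{-\pi is}\Gamma(1+s)\Gamma(1-s)\Gamma(1+\nu-s).$$
Riemann--Roch applied to $0\to T_Y\to p^*T_X\to j_*(\varpi^*N_{Z/X}/\sO_E(E))\to0$ shows that the main term of \eqref{init} is $p^*\hG_X+j_*(\phi(\epsilon)\varpi^*\hG_Z)$, where $\phi(s)=(g(s)w^s-g(0))/s$. For $r=1,2$, consider the absolutely convergent integrals
$$I_r=-\frac1{2\pi i}\int_{\re s=-1/2}\frac{g(s)w^s\,ds}{s^r(s-\nu)},$$
and set $b=\hG_ZI_1$ and $a=\hG_X-i_*(\hG_ZI_2)$. The function $G(s)=g(s)/(s(s-\nu))$ satisfies $G(s-1)=(\nu-s)G(s)$. Shifting the contour gives $(w\partial_w-\nu+w)I_1=g(0)=\Gamma(1+\nu)$. Together with $w\partial_wI_2=I_1$, this is \eqref{ab}. Moving the contour to $\re s=1/2$ gives $I_1=\phi(\nu)+o(1)$ and $I_2=(\phi(\nu)-\phi(0))/\nu+o(1)$ as $w\to0$. By \eqref{key}, this is \eqref{init}. Finally, $I_r=O(w^{-1/2})$ as $w\to\infty$.
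\end{proof}

\subsection{Proof of Proposition \ref{blowup}}
Assume that $X$ or $Y$ is convergent. Apply Lemma \ref{transport} in the coordinates of the convergent side. By \eqref{unit}, the change of variables converges. By Lemma \ref{germ}, both $X$ and $Y$ are convergent.

The sum $G_+$ is asymptotic to $\Psi_0$ on the ray $\arg z=\pi$. Like $\Psi_0$, it intertwines the central systems and multiplication by $D$. Write $G_+s_v^0=(s^0_{v'},s^0_{v''})$. Since $z^\mu s^0_{v'}=(1+O(z))z^{c_1(X)}\hG_X\Ch(v')$, Lemma \ref{central} and \eqref{lead} show that $v'=\Rp v$, and that $v''=-2\pi u$ when $v=\iota u$.

Take $x$ small and invariant, such that the three corresponding parameters are general for $Y$, $X$ and $Z$. This is possible because the change of variables is an equivariant local biholomorphism. Take $\theta$ near $3\pi/4$ and admissible for all three. The matrix $M'G_+M^{-1}$ sends $s_v$ to $(s_{v'},s_{v''})$, so Lemma \ref{transport} gives
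$$\rho_\theta(s_v)=\min(\rho_\theta(s_{v'}),\rho_\theta(s_{v''})).$$
The finite values of $\rho_\theta$ are close to $0$ for $X$, and close to $-\cos\theta>0$ for $Z$. The Stokes flag of $Y$ thus consists of the image by $\iota$ of that of $Z$, followed by the inverse image by $\Rp$ of that of $X$. By \eqref{semi} and \eqref{orlov}, the pieces of $Y$ are the images of those of $Z$ by $\iota$ and of those of $X$ by $p^!$. As $Z$ is standard, the proposition follows from \eqref{orlov}.\qed

\section{Quadric surface bundles}
\label{sec4}

\subsection{Models}
\label{parmodels}
Let $\varphi$, $n$ and $m$ be as in the introduction. Near a closed point with uniformizer $\pi$, the form $\varphi$ is similar to $\varphi'\perp\pi\varphi''$, where $\varphi'$ and $\varphi''$ are unimodular and $\varphi''$ has minimal rank. This rank is $1$ at $n$ geometric points, $2$ at $m$ geometric points, and $0$ elsewhere. Gluing gives a vector bundle $\sE$ on $\bP^1_k$ and a form $\sE\to\sO(l)$ whose discriminant has degree
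$$\delta:=n+2m=4l-2\deg\sE.$$
We call its zero locus $V$, in the bundle of lines of $\sE$, a \emph{minimal model} of $\varphi$. Let $h$ be the class of $\sO_V(1)$ and $f$ the class of a fibre.

\begin{thm}
\label{obstruction}
Assume that $n+m\geq4$ and that $V$ is $k$-rational. Then $m=0$. If moreover $\varphi$ is anisotropic, then $n=4$, and either $l$ is odd or the fibre over some closed point $P$ of odd degree contains a line defined over $k(P)$.
\end{thm}

The rest of this section is the proof. Descending to a finitely generated field, we may assume that $k\subseteq\C$.

If $n>0$, let $Y$ be the blow-up of the singular points of $V$. These are nodes, two in each of the $m$ reducible geometric fibres.

If $n=0$, the discriminant is constant modulo squares, and adjoining its square root to $k$ does not change $m$. So we may assume that $V$ is birational to $Y:=S\times\bP^1$, where $S\to\bP^1$ is a relatively minimal conic bundle with $m$ singular geometric fibres.

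In both cases we use \S\ref{parbd}(3), with $D=f$ and $-\tau^\circ$ a large real ample class. Thus only vertical curves contribute to $U$.

\subsection{Vertical quantum cohomology}

\begin{prop}
\label{spectrum}
For suitable $\tau^\circ$, the eigenvalues of $U$ are real, and one of them, $u$, has the following properties. Put $\kappa=(4-n-m)/2$.
\begin{enumerate}[(i)]
\item The invariant part of the generalized eigenspace of $u$ has a basis $(e,fe)$ with $(U-u)e=\kappa fe$.
\item If $m>0$, there is a subspace of $H(Y)$, stable under $U$ and $\mu$ and non-degenerate for the Poincar\'e pairing, on which $u$ is a simple eigenvalue.
\end{enumerate}
If $n>0$, then $u=0$. If $m=0$, there are three eigenvalues, each of multiplicity $2$.
\end{prop}

\begin{proof}[Proof when $n=0$]
Let $c=c_1(S)$. Give weight $e^{\tau^\circ\cdot\beta}=y$ to the components $F$ of the singular fibres of $S$, hence weight $y^2$ to $f$. Give weight $y'^2$ to the factor $\bP^1$, with $y,y'>0$ distinct. By the product formula, $U=U_S\otimes1+1\otimes U_{\bP^1}$. Here $U_S1=c$, $U_S\pt=2y^2f$ and, for a divisor $a$,
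$$U_Sa=ca+y\sum_F(a\cdot F)F+2y^2(a\cdot f).$$
On the invariant part $\langle1,c,f,\pt\rangle$, the eigenvalues of $U_S$ are $\pm2y$, each twice. Since $c^2=(8-m)\pt$, the class $e_S=c-2y-2f$ satisfies $(U_S+2y)e_S=(4-m)(\pt-yf)=\kappa fe_S$. The difference $d$ of the components of a singular fibre satisfies $U_Sd=-2yd$. Take $u=2y'-2y$, let $e$ be the tensor product of $e_S$ with a $2y'$-eigenvector of $U_{\bP^1}$, and use $d\otimes H(\bP^1)$ in (ii).
\end{proof}

Assume now that $n>0$, and put $c=c_1(Y)$. A reducible geometric fibre of $Y$ has four components: two exceptional quadrics $E_1,E_2$, and two planes $\Pi_1,\Pi_2$ blown up at the nodes. The planes meet along a $(-1,-1)$-curve.

\'Etale locally on the base, $V$ has equation $x_0x_1=tx_2x_3$. The functions $x_0/x_2$ and $x_0/x_3$ identify $Y$ locally with a small resolution of $S_0\times_{\bP^1}S_0$, where $S_0$ is the blow-up of $\bP^1\times\bP^1$ at a point. Each component $F$ thus has two rulings, whose classes add up to $cF$. Flopping $\Pi_1\cap\Pi_2$ gives the other small resolution, in which planes and quadrics exchange roles. Call a plane and a quadric of the same fibre \emph{adjacent}. Then $F'\cdot cF$ is $-2$ if $F'=F$, is $1$ if $F'$ is adjacent to $F$, and is $0$ otherwise.

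Let $E$ be the sum of all the exceptional quadrics, and take $\tau^\circ$ in the span of $h$, $f$ and $E$. A vertical class $\beta$ then has weight $y^{(c-h)\cdot\beta}y'^{\,h\cdot\beta}$, for some $y,y'>0$. Put $q=yy'$, and let $y_F$ be $y$ for a quadric and $y'$ for a plane. Let $\Lambda\subset Y\times Y$ be the closure of the set of pairs of points lying on a line in a smooth fibre. We view $\Lambda$ as an operator on $H(Y)$.

\begin{lem}
\label{GW}
With $F$ running over the components of the reducible fibres,
$$Ua=ca+\sum_Fy_F\big((a,cF)F+(a,F)cF\big)+2q\Lambda(a)+2\sum_F(q-y_F^2)(a,F)F.$$
\end{lem}

\begin{proof}
A class $\beta$ contributes its two-point correspondence, multiplied by its weight and by $d=c\cdot\beta\geq0$. This correspondence is a cycle of dimension $d+2$ on $Y\times_{\bP^1}Y$. Curves in irreducible fibres have even $d$, so only $d=1,2$ contribute. For $d=2$, the cycle is $\Lambda$ away from the reducible fibres, with weight $q$. Its other components are products $F\times F'$, whose coefficients are the virtual numbers of curves through general points of $F$ and $F'$.

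The contributions of a reducible fibre depend only on an \'etale neighbourhood of it, so they can be computed on the small resolution of $S_0\times_{\bP^1}S_0$. By Li and Ruan \cite{LR}, they are invariant under the flop, which exchanges $h\cdot\beta$ and $d-h\cdot\beta$. Therefore $0\leq h\cdot\beta\leq d$, and the case $h\cdot\beta=d$ follows from the case $h\cdot\beta=0$.

If $h\cdot\beta=0$, the curves lie in a quadric $F$, whose normal bundle is $\sO(-1,-1)$. For $d=1$ they are its rulings, which are unobstructed and give $F\times cF+cF\times F$. For $d=2$, those through two general points form a pencil of $(1,1)$-curves. The obstruction line bundle on this pencil has Euler characteristic $-\chi(F,\sO(-1,-1))=0$, hence degree $-1$. We get $-F\times F$.

There remains $d=2$, $h\cdot\beta=1$. Suppose that $F$ is a plane. The curve consists of a line through the general point of $F$ and, if this line meets a node, of one ruling attached to it. So it contains a general point of $F'$ only if $F'=F$. There is then exactly one such curve, and it is unobstructed. The case of two quadrics follows by flopping. We get $F\times F$ for each $F$, with weight $q$.
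\end{proof}

\begin{proof}[Proof of Proposition \ref{spectrum} when $n>0$]
Put $\xi=h+\frac l2f$. Then
$$\xi^3=\delta\,\pt,\qquad c=2\xi+(2-\tfrac\delta2)f-E,\qquad c^3=(48-4\delta-4m)\pt,\qquad c^2F=2\pt.$$
One has $\Lambda(\pt)=\frac12cf$, $\Lambda(cf)=4f$, and $\Lambda(a)=\frac12(a,cf)$ for a divisor $a$. The two local projections to $S_0$ show that $\Lambda(cF)$ is $2F$ plus the two components adjacent to $F$.

Let $\sigma\subset V$ be a general curve cut by two very ample divisors in $h+\Z f$. It meets each plane once. The divisor $\Lambda(\sigma)$ is the horizontal part of the divisor of the norm, from $\sigma$ to $\bP^1$, of the equation of the fibrewise tangent plane. This norm has class $2\xi+(\xi\cdot\sigma)f$. By the local equation, it vanishes to order $1$ along each plane and to order $2$ along each quadric. Hence $\Lambda(\xi^2)=2\xi+(\delta-m)f-E$. As $c^2=4\xi^2+(8-2\delta)\xi f-cE$, we find
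$$\Lambda(c^2)=4c+(8+2\delta-6m)f.$$
Lemma \ref{GW} now gives $Uf=cf$, $U(cf)=8\pt+8qf$, $U\pt=q\,cf$, and
\begin{align*}
U(c^2)&=(48-4\delta-4m)\pt+2\sum y_FcF+8qc+(16+4\delta-8m)qf-4\sum y_F^2F,\\
U\Big(\sum y_FF\Big)&=\sum y_FcF+2mqf-2\sum y_F^2F.
\end{align*}
The invariant class $e=c^2-8q-2\sum y_FF+(m-4)cf$ therefore satisfies
$$fe=8(\pt-qf),\qquad Ue=(16-4\delta+4m)(\pt-qf)=\kappa fe.$$

For each reducible fibre, let $d=E_1-E_2$. Then $Ud=cd-2yd$ and $U(cd)=4y^2d-2y\,cd$. So $\langle d,cd\rangle$ is a stable non-degenerate plane with eigenvalues $0$ and $-4y$, which proves (ii). The same holds for $d=\Pi_1-\Pi_2$, with $y'$ in place of $y$. Since the residue forms are anisotropic, each of these planes is acted on as $-1$ by some element of $\Gamma_k$.

The invariant classes thus lie in the orthogonal $H^+$ of all these planes. It is spanned by $I=\langle f,cf,\pt\rangle$, by the classes $a=E_1+E_2$ and $ca$ of the various fibres, and by $1,c,c^2$. This gives a stable filtration in three steps. On $I$ the eigenvalues are $0,\pm4\sqrt q$. Modulo $I$,
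$$Ua=ca-2(y+y')a,\qquad U(ca)=4(y-y')^2a-2(y+y')ca,$$
with eigenvalues $-4y,-4y'$. On the last quotient, $1\mapsto c\mapsto c^2+8q$ and $c^2\mapsto8qc$, with eigenvalues $0,\pm4\sqrt q$. So $0$ has multiplicity $2$ on $H^+$, and the proposition follows.
\end{proof}

\subsection{The Euler form}
Let $A=A_u\subset H(Y)$ be the Stokes piece of the central system for $\theta=0$. Let $Q$ be a smooth fibre over a $k$-point. Vertical virtual classes restrict to those of $Q$, so $s_v^0|_Q=z^{1/2}s_{v|_Q}$. Restriction to $Q$ thus respects Stokes decompositions.

The decomposition for $Q_\C=\bP^1\times\bP^1$ follows from \eqref{P1}. If $n=0$, each piece is spanned by a line bundle. If $n>0$, the pieces for $4\sqrt q$, $0$ and $-4\sqrt q$ are
\begin{equation}
\label{Qpieces}
\langle\sO\rangle,\qquad\langle\sO(-1,0),\sO(0,-1)\rangle,\qquad\langle\sO(-1,-1)\rangle.
\end{equation}
In all cases, $\chi_Q$ is positive definite on the integral classes of each piece.

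\begin{lem}
\label{euler}
For $v\in A^{\Gamma_k}$, one has $\chi(v,v)=\frac\kappa2\chi_Q(v|_Q,v|_Q)$.
\end{lem}

\begin{proof}
Multiplication by $f/z$ commutes with $\nabla=z\partial_z-U/z+\mu$. By Proposition \ref{spectrum}(i), the invariant part of the formal block of $u$ is free over $\C[[z]][f]/(f^2)$, on a generator $\tilde e=e+O(z)$. After multiplying $\tilde e$ by a unit, $\nabla\tilde e=(a-(u+\kappa f)/z)\tilde e$ for some $a\in\C$. For $v\in A^{\Gamma_k}$ and $0\leq\arg z\leq\pi$, we get an expansion
$$s_v^0\sim e^{-u/z}z^{-a}\big(1+\kappa z^{-1}f\log z\big)\big(v_0+v_1z^{-1}f\big)\tilde e,\qquad v_0,v_1\in\C.$$
Insert it in \eqref{pairing}. Since $(fe,e)\neq0$, the leading term shows that $a=-1/2$, and that $\chi(v,w)$ is a fixed non-zero multiple of $\pi i\kappa v_0w_0+v_0w_1-v_1w_0$. For $w=v\otimes\sO_Q$ one has $s^0_w=2\pi iz^{-1}fs_v^0$, so $w_0=0$ and $w_1=2\pi iv_0$. Hence $\chi(v,v)=\frac\kappa2\chi(v,v\otimes\sO_Q)$, as claimed.
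\end{proof}

\subsection{Proof of Theorem \ref{obstruction}}
By Theorem \ref{thstandard} and Lemma \ref{degen}, the central Stokes decomposition has $k$-algebraic projectors, and $A$ is a sum of pieces of a standard decomposition. As $\kappa\leq0$, Lemma \ref{euler} shows that none of these pieces satisfies (a). Each piece satisfying (b) contributes $2$ to $\dim A^{\Gamma_k}=2$. So $A\simeq H(B)$ for a connected curve $B$, compatibly with $\chi$, $K$ and $\oK$.

\medskip
\emph{Step 1}: $m=0$. Otherwise, Proposition \ref{spectrum}(ii) splits the central system orthogonally. By \eqref{pairing}, $A$ is then the sum of a line and of a subspace orthogonal to it on both sides. So the alternating form $\chi(v,w)-\chi(w,v)$ is degenerate on $A$. By Riemann--Roch, it is non-degenerate on $H(B)$, a contradiction.

From now on $Y=V$ and $n\geq4$. Since $\dim A=2$, the curve $B$ is geometrically connected, and $\oK(B)=\Z[\sO_B]\oplus\Z\,\pt$.

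\medskip
\emph{Step 2}: if $n>4$, then $\varphi$ is isotropic. For $v\in A\cap\oK(V)$, write
$$v|_Q=r(v)\big([\sO(-1,0)]+[\sO(0,-1)]\big),\qquad r(v)\in\Z.$$
By Tsen's theorem, $V_{\ok}\to\bP^1$ has a section. Its structure sheaf restricts on $Q$ to $[\sO]-[\sO(-1,0)]-[\sO(0,-1)]+[\sO(-1,-1)]$. By \eqref{Qpieces}, its projection to $A$ has $r=-1$. On the other hand $\chi(v,v)=\kappa r(v)^2$ with $\kappa\neq0$, so $r$ vanishes on the point class of $B$. Hence the class $w\in K(V)$ corresponding to $[\sO_B]$ has $r(w)=\pm1$. The $1$-cycle $c_2(r(w)w)$ is defined over $k$ and has degree $1$ over $\bP^1$. By Springer's theorem, $\varphi$ is isotropic.

\medskip
\emph{Step 3}: the case where $n=4$, $l$ is even and $\varphi$ is anisotropic. Let $w_\pm\in K(V)$ be the projections of $[\sO_V]$ to $A_{4\sqrt q}$ and of $[\sO_V(-1)]$ to $A_{-4\sqrt q}$. By \eqref{Qpieces}, they restrict to line bundles on $Q$. The classes $w_\pm$ and $w_\pm\otimes\sO_Q$ thus have a unimodular Gram matrix, and generate $A_{\pm4\sqrt q}\cap\oK(V)$. It follows that $\oK(V)/K(V)\simeq\oK(B)/K(B)$, a cyclic group.

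One has $\mathrm{Pic}(V_{\ok})=\Z h\oplus\Z f$. All triple intersection numbers are even, since $V$ has class $2h+lf$. So $v\mapsto(c_2(v)\cdot f,c_2(v)\cdot h)$ is a homomorphism $\oK(V)\to(\Z/2)^2$. A section and a vertical line show that it is onto. It therefore does not vanish on $K(V)$. By Springer's theorem, we obtain a $1$-cycle $\gamma$ over $k$ with $\gamma\cdot f$ even and $\gamma\cdot h$ odd.

On the generic fibre, $\gamma$ is rationally equivalent to a multiple of $h^2$. As $h^3$ is even, $V$ contains an integral vertical curve of odd degree. It lies over a closed point $P$ of odd degree and has odd degree over $k(P)$. A general plane section of the fibre over $P$ is then a smooth conic with a $k(P)$-point. If this fibre is smooth, the parity of the degree also forces its rulings to be defined over $k(P)$. Whether it is smooth or a cone, it contains a $k(P)$-line.\qed

\section{Complete intersections of two quadrics}
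\label{sec5}

\subsection{Pencils}
\label{parpencils}
Let $X=\{\psi_0=\psi_1=0\}\subset\bP^5_k$ be a geometrically integral complete intersection with a smooth $k$-point $x$. Assume that $\psi_0+t\psi_1$ is non-degenerate. It is then the sum of a hyperbolic plane containing $x$ and of a form $\varphi$ of rank $4$, and $X$ is birational to a minimal model of $\varphi$ (see \cite[\S3]{CTSSD}). Indeed, the line joining $x$ to a general point of $X$ lies on a unique quadric of the pencil, and a general such line meets $X$ in one further point. By Amer's theorem, $\varphi$ is isotropic if and only if $X$ contains a $k$-line.

The vertices of two distinct quadrics of the pencil are orthogonal for all of its members. If the determinant has three double roots, each of corank $2$, the pencil is therefore of the form $\sum_{a=1}^3(t-t_a)r_a$ over $\ok$, where the $r_a$ are non-degenerate binary forms in separate variables. So $X$ is toric in this case.

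\begin{lem}
\label{small}
Let $V$ be a minimal model of an anisotropic form $\varphi$, with $\sE$ twisted so that $l\in\{0,1\}$.
\begin{enumerate}[(i)]
\item If $\delta=0$, then $V$ is smooth and $V(k)=\varnothing$. If $\delta=2$, then $V$ is birational to a quadric.
\item If $\delta=4$ and $l=1$, then $\varphi$ is similar to some $\varphi_0+t\varphi_1$, and $V$ is $k$-rational.
\item If $(n,m,l)=(0,2,0)$, then $|h|$ maps $V$ birationally onto a toric intersection of two quadrics.
\item If $(n,m,l)=(0,3,1)$, then $V$ is birational to a toric intersection of two quadrics.
\end{enumerate}
\end{lem}

\begin{proof}
By anisotropy, all summands of $\sE$ have degree $\leq0$. Recall that $\delta=4l-2\deg\sE$.

(i) Here $l=0$. Either $\sE=\sO^4$ and the form is constant, or $\sE=\sO^3\oplus\sO(-1)$ and an affine chart of $V$ has an equation of degree $2$.

(ii) Here $\sE=\sO^4$, and $t=-\varphi_0/\varphi_1$ on $V$.

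(iii) If $\sE$ contained $\sO^3$, all fibres would have rank $\geq3$. So $\sE=\sO^2\oplus\sO(-1)^2$. After completing squares, $\varphi$ is the sum of a constant binary form and of a form of bidegree $(2,2)$ in $(t,w)$, which vanishes identically for two values of $t$. Over $\ok$, the equation of $V$ is thus $x_4x_5=t_0t_1w_0w_1$. Put $(x_0,\dots,x_3)=(t_0w_0,t_1w_1,t_0w_1,t_1w_0)$.

(iv) Here $\sE=\sO^3\oplus\sO(-1)$, so $\varphi=a(x)+wb(x)+w^2g$, with $a$, $b$, $g$ of degrees at most $1$, $2$, $3$ in $t$. Introduce $w'=tw$ to rewrite this with coefficients linear in $t$, and add the term $x'(w'-tw)$. We get a pencil in six variables whose reduction at the coordinate point of $x'$ is $\varphi$. Its members have the same coranks and the same discriminant as the fibres of $V$. Now apply the discussion preceding the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{B}}
\label{parB}
Let $P$ be a closed point over which the fibre of a minimal model has rank $2$ or contains a $k(P)$-line. Locally, the form is then $\varphi'\perp\pi\varphi''$ with two binary forms, or is hyperbolic, or is the sum of a hyperbolic plane and of $\langle a,b\pi\rangle$. Multiplying by $\pi$ gives a form of the same shape. So there is another minimal model, with $l$ replaced by $l-\deg P$.

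Assertion (i) and the necessity in (ii) now follow from Theorem \ref{obstruction} and Lemma \ref{small}(ii). The sufficiency in (ii) is seen by solving for $t$.

In (iii), either $\delta\leq2$ or $(n,m)$ is one of $(2,1)$, $(0,2)$, $(0,3)$. When $m$ is odd, we may assume that $l$ is odd, by the above. Every case is then covered by Lemma \ref{small}.\qed

\subsection{Proof of Theorem \ref{A}}
\label{parA}
A $k$-rational variety has a smooth $k$-point, so we assume throughout that $X$ has one. All quadrics containing $X$ have rank $\geq3$.

If (ii) holds, projection from the singular point is birational onto a quadric, because $X$ is not a cone. So $X$ is $k$-rational. If $X$ is toric, it contains a torsor under its torus as a dense open subset. The stabilizer of a smooth $k$-point is a quasi-trivial torus, so this torsor is trivial, and $X$ is $k$-rational if and only if (iv) holds.

Assume from now on that (ii) fails. The form $\psi_0+t\psi_1$ is then non-degenerate. Otherwise, differentiating in $t$ would show that a vector $v(t)$ in its kernel lies on $X$, and its values would be singular $k$-points. By \S\ref{parpencils}, condition (i) implies that $X$ is $k$-rational. We may thus also assume that (i) fails. By the theorems of Amer and Springer, $X$ then has no line over any extension of odd degree.

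\medskip
\emph{Case 1}: $X$ contains a quadric surface $\Sigma$ over $k$. The span of $\Sigma$ lies on a quadric $Q_0\supset X$ of rank $3$ or $4$. The residual three-dimensional linear spaces of $Q_0$ form the projectivization of a bundle $\sE$ of degree $-2$ on $\bP^1_k$. They cut out on $X$ a quadric surface bundle $V\to\bP^1_k$ with $l=0$, whose discriminant is a binary quartic. The map $V\to X$ is an isomorphism away from the vertex of $Q_0$, which meets $X$ only in singular points. So $V$ has no singular $k$-point, and its generic fibre is smooth. In particular, (iii) implies that $X$ is $k$-rational.

Conversely, suppose that $X$ is $k$-rational and that the generic fibre is anisotropic. The discriminant has no multiple root in $\bP^1(k)$: a fibre of rank $\leq2$ would contain a $k$-line, and the vertex of a fibre of rank $3$ would be singular on $V$. If the discriminant is separable, then $V$ is a minimal model with $n=4$ and $l=0$. Theorem \ref{obstruction} gives a line over an extension of odd degree, a contradiction. So the discriminant has two conjugate double roots, $n=0$ and $m\in\{0,2\}$. Lemma \ref{small}(i) excludes $m=0$. Hence $V$ is a minimal model, $X$ is toric by Lemma \ref{small}(iii), and (iv) holds.

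\medskip
\emph{Case 2}: $X$ contains no quadric surface over $k$. We assume that $X$ is not toric, and show that it is not $k$-rational. Let $P$ be a closed point at which $\det(\psi_0+t\psi_1)$ has a multiple root, and let $Q_P$ be the corresponding quadric over $k(P)$.

The vertex of $Q_P$ contains no $k(P)$-point of $X$. Indeed, such a point would be a singular $k$-point if $\deg P=1$. Otherwise its conjugates, which are distinct and pairwise orthogonal, would span a positive-dimensional linear subspace of $X$ defined over $k$. The other members of the pencil are thus anisotropic on this vertex. So the multiplicity of $P$ is equal to the corank of $Q_P$, which is $2$ or $3$. As $X$ is not toric, $\deg P\leq2$.

Next, $Q_P$ contains no $\bP^3$ defined over $k(P)$. Such a space would cut out a quadric surface on $X$ if $\deg P=1$. If $\deg P=2$, its intersection with its conjugate would contain a $k$-line of $X$. But $Q_P$ has a smooth $k(P)$-point, since $X$ has a smooth $k$-point. So $Q_P$ has rank $4$ and Witt index $1$.

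It follows that $P$ is a double root, at which both residue forms of the form $\varphi$ of \S\ref{parpencils} are anisotropic of rank $2$. Since $X$ is not toric, there are at most two geometric double roots. Therefore $(n,m)$ is $(6,0)$, $(4,1)$ or $(2,2)$. As $\varphi$ is anisotropic, Theorem \ref{obstruction} shows that $X$ is not $k$-rational.\qed

\begin{rem}
\label{cones}
Let $X$ be a cone over a geometrically integral intersection of two quadrics $S\subset\bP^4_k$. If $X$ is $k$-rational, so is $S$. Indeed, $S\times\bP^1$ is $k$-rational, so $S$ has a smooth $k$-point. If $S$ has a singular $k$-point, it is birational to a quadric or is a cone over a curve, and the claim is clear. Otherwise, as in \S\ref{parpencils}, it is birational to a relatively minimal conic bundle over $\bP^1_k$. This conic bundle has at most three singular geometric fibres, by Theorem \ref{obstruction} with $n=0$. It is therefore $k$-rational \cite{Isk}.
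\end{rem}

\subsection{Examples over real closed fields}
\label{parC}

\begin{proof}[Proof of Corollary \ref{Cor}]
Take $\varphi=\langle1,1,1,-g\rangle$. If $g\geq0$, it is a sum of two squares, so $\varphi$ is isotropic. Otherwise $\varphi$ is anisotropic. It has $m=0$, $n\geq4$, and a minimal model with $l=0$ and $\sE=\sO^3\oplus\sO(-n/2)$. A fibre over an $R$-point has a plane section without $R$-points, so it contains no $R$-line. Theorem \ref{obstruction} concludes.
\end{proof}

\begin{rem}
If $\deg g\leq4$, adding the variable $t^2$ realizes this threefold as an open subset of an intersection of two quadrics. The latter has no $R$-line and no singular $R$-point, and contains quadric surfaces. Taking $g>0$ shows that condition (iii) cannot be omitted from Theorem \ref{A}. Letting $g$ change sign shows that the presence of a quadric surface alone is not enough.
\end{rem}

\end{document}
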